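# No roughening in three or more dimensions, and Kotecký's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an infrared bound for arbitrary isotropic nearest-neighbour interactions on $\mathbb Z^d$, $d\ge3$, including hard constraints. It uses diagonal reflections and no Gaussian domination. We deduce three results for every $d\ge3$. Every integer- or real-valued random surface with an even potential of at least power growth has a localized phase. Uniform graph homomorphisms from $\mathbb Z^d$ to $\mathbb Z$ have bounded variance. The three-state Potts antiferromagnet has long-range order at low temperature, which proves Kotecký's conjecture. We also construct tilted interface states of the Ising model in dimensions $d\ge4$ throughout the ordered phase.

## 1. Results

Jiang and Lang [17] proved that the Ising model on $\mathbb Z^d$, $d\ge4$, has no roughening transition: its horizontal Dobrushin states are not translation invariant for any $\beta>\beta_c$. This is one case of a general prediction, that surfaces of dimension at least three are never rough, whatever the interaction. Their proof uses the infrared bound of Fröhlich, Simon and Spencer [13], which needs an interaction of a special form. We remove that restriction.

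Throughout, $\Lambda_n=[-n,n]^d\cap\mathbb Z^d$, and $Q$ is the even sublattice of $\mathbb Z^d$.

**Theorem 1.** Let $d\ge3$, and let $A$ be $\mathbb Z$ with counting measure or $\mathbb R$ with Lebesgue measure. Let $V:A\to(-\infty,+\infty]$ be even, measurable, and finite on a set of positive measure. Suppose $V(t)\ge c|t|^p-c'$ for some $c,c'>0$ and $0<p\le2$. Then the Hamiltonian $\sum_{x\sim y}V(h_x-h_y)$ has a translation-invariant Gibbs measure on $A^{\mathbb Z^d}$ with $\mathbb E|h_0|^p<\infty$.

There is no assumption of convexity or low temperature. For integer heights, localization at all temperatures was known for special potentials, notably the discrete Gaussian and solid-on-solid models [6, 13, 16]. For real heights it was known under structural hypotheses, such as forms of strict convexity or strict monotonicity; see [5, 7, 19, 23]. Sheffield [24, §10.2.2] conjectured localization for all convex potentials and all slopes. Adhikari, Gheissari and Peled [1] proved this when two coordinates have zero slope and even, low-temperature interactions.

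Theorem 1 gives a zero-slope Gibbs measure for every isotropic convex potential at every temperature. It includes uniform Lipschitz functions and the hammock potential $V=\infty\cdot\mathbf 1_{|t|>1}$ of Brascamp, Lieb and Lebowitz [5].

Call a finite set $\Lambda\subset\mathbb Z^d$ an *even domain* if its outer vertex boundary $\partial\Lambda$ lies in $Q$. Let $\mathbb P_\Lambda$ be uniform on functions $h:\Lambda\cup\partial\Lambda\to\mathbb Z$ that vanish on $\partial\Lambda$ and satisfy $|h_x-h_y|=1$ on edges. Functions satisfying this edge condition are called homomorphisms.

**Theorem 2.** For every $d\ge3$, $\sup_{\Lambda}\sup_{x\in\Lambda}\mathbb E_\Lambda h_x^2<\infty$, where $\Lambda$ ranges over even domains.

This was conjectured for all $d\ge3$ (see [9]) and known for sufficiently large $d$ [14, 21]. It fails for $d=2$ [9].

The three-state Potts antiferromagnet has spins $\sigma_x\in\mathbb Z/3\mathbb Z$ and weight $e^{-\beta}$ for each monochromatic edge. At $\beta=\infty$ it is the model of uniform proper 3-colourings. Put $\zeta=e^{2\pi i/3}$.

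**Theorem 3.** For every $d\ge3$ there are $\beta_0<\infty$ and $c>0$ such that, for each finite $\beta\ge\beta_0$, some $Q$-ergodic Gibbs measure satisfies
$$|\mathbb E\zeta^{\sigma_0}-\mathbb E\zeta^{\sigma_{e_1}}|\ge c .$$
At $\beta=\infty$ this difference is nonzero for every $Q$-ergodic measure of maximal entropy. In both cases there are at least six such measures.

This is the long-range order conjectured by Kotecký [18]. It was known only for sufficiently large $d$: at $\beta=\infty$ by Peled [21] and Galvin, Kahn, Randall and Sorkin [14], and at positive temperature by Feldheim and Spinka [10].

Finally, let $\mu^\pm$ be the pure phases of the zero-field Ising ferromagnet.

**Theorem 4.** Let $d\ge4$ and $\beta_c(d)<\beta<\infty$. Let $\mathbf n\in\mathbb R^d\setminus\{0\}$ have three zero coordinates, or four coordinates of equal absolute value. Then the zero-field Ising model has a Gibbs state which, seen from $y$, converges to $\mu^\pm$ as $y\cdot\mathbf n\to\pm\infty$. Consequently, for $d\ge5$ there are uncountably many extremal Gibbs states at every such $\beta$.

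The result of [17] concerns coordinate directions. I know of no earlier construction for $\mathbf n=(1,1,1,1)$ in $d=4$ at any temperature.

**Method.** Reflection positivity makes the gradient normal to a mirror negatively correlated between parallel layers. The layers must then be almost orthogonal. Irreducibility of the root system lets us iterate this from layers down to single sites (§2). The argument needs one state that is reflection positive in all diagonal mirrors, which a torus does not provide. We obtain such a state from a vanishing long-range perturbation (§3).

Diagonal reflections appear in [20], and were used to compare Fourier modes of the Ising model in [2]. Reflection-positive long-range kernels come from [12]. Selecting an Ising state by a weak field and then applying Bodineau's theorem follows [17].

**Scope.** We do not treat general slopes. Theorem 1 is an infinite-volume statement, and we prove its zero-boundary counterpart only for homomorphisms. The constant $\beta_0$ is not explicit. Standard facts about Gibbs measures are taken from [11, 15].

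## 2. An infrared bound from mirrors

Let $d\ge3$ and $R=\{\pm e_i\pm e_j:i\ne j\}$. These *roots* generate $Q$. For $\alpha\in R$ and $j\in\mathbb Z$, let
$$\theta_{\alpha,j}x=x-(x\cdot\alpha-j)\alpha$$
be the reflection in the *mirror* $\{x\cdot\alpha=j\}$. It is an automorphism of $\mathbb Z^d$ that preserves $Q$. Write $\theta_\alpha=\theta_{\alpha,0}$. The group generated by the $\theta_\alpha$ acts transitively on $R$.

No edge has its endpoints strictly on opposite sides of a mirror. Suppose a finite-volume nearest-neighbour model is invariant under $\theta=\theta_{\alpha,j}$. Given the spins on the mirror, the two sides are independent and are mirror images in law. Hence
$$\mathbb E[F\cdot(F\circ\theta)]\ge0\quad\text{for real $F$ depending on the spins in }\{x\cdot\alpha\ge j\}.\tag{1}$$

Call $C:Q\to\mathbb R$ **mirror-positive** if it is positive definite, $C\circ\theta_\alpha=C$ for all $\alpha\in R$, and
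$$\sum_{x,y}a_xa_y\,C(x-\theta_{\alpha,j}y)\ge0\tag{2}$$
for all $\alpha,j$ and all finitely supported real $a$ on $\{x\in Q:x\cdot\alpha\ge j\}$. The number $\Delta=C(0)-C(\alpha)$ then does not depend on $\alpha$.

Let $\widehat Q$ be the dual torus of $Q$, with Haar probability measure $dk$. Put
$$\mathcal E(k)=|R|^{-1}\sum_{\alpha\in R}|e^{ik\cdot\alpha}-1|^2 .$$
On $\widehat Q$ this vanishes only at $0$, near which it is comparable to $|k|^2$. Thus $1/\mathcal E$ is integrable.

**Theorem 5.** If $C$ is mirror-positive, then
$$C(x)=m+\int_{\widehat Q}e^{ik\cdot x}s(k)\,dk,\qquad m\ge0,\qquad 0\le s(k)\le \frac{2\cdot16^d\,\Delta}{\mathcal E(k)} .$$

*Proof.* Choose vectors $(f_x)_{x\in Q}$ spanning a real Hilbert space, with $\langle f_x,f_y\rangle=C(x-y)$. Translations by $Q$ and the reflections act on this space by isometries. For finitely supported real $g$, put
$$D_\alpha g=\sum_x g_x(f_{x+\alpha}-f_x).$$

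*Step 1: layers are almost orthogonal.* We claim that
$$\|D_\alpha g\|^2\le4\sum_{j\in\mathbb Z}\|D_\alpha(g\mathbf 1_{x\cdot\alpha=j})\|^2.\tag{3}$$
Fix $j_0\in\{0,1\}$. For finitely supported $\phi,\psi$ on $\{y\in Q:y\cdot\alpha=j_0\}$, define
$$U_n\phi=\sum_y\phi_y(f_{y+(n+1)\alpha}-f_{y+n\alpha}),\qquad \gamma_n(\phi,\psi)=\langle U_0\phi,U_n\psi\rangle .$$
The reflection $\theta=\theta_{\alpha,j_0+n+1}$ sends $y+l\alpha$ to $y+(n+1-l)\alpha$. It therefore sends $U_n\phi$ to $-U_0\phi$ and $U_0\phi$ to $-U_n\phi$. So $\gamma_n$ is symmetric, and $\gamma_{-n}=\gamma_n$.

For $n\ge1$, the vector $U_n\phi$ involves only sites with $x\cdot\alpha\ge j_0+2n\ge j_0+n+1$. By (2),
$$\gamma_n(\phi,\phi)=-\langle\theta U_n\phi,U_n\phi\rangle\le0 .$$
It follows that
$$0\le\frac1N\Big\|\sum_{n=0}^{N-1}U_n\phi\Big\|^2=\gamma_0(\phi,\phi)-2\sum_{n=1}^{N-1}\Big(1-\frac nN\Big)|\gamma_n(\phi,\phi)|.$$
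Letting $N\to\infty$ gives $\sum_{n\ne0}|\gamma_n(\phi,\phi)|\le\gamma_0(\phi,\phi)$.

Since each $\gamma_n$ is symmetric and semidefinite, $2|\gamma_n(\phi,\psi)|\le|\gamma_n(\phi,\phi)|+|\gamma_n(\psi,\psi)|$. Hence, for any finite family $(\phi_n)$,
$$\Big\|\sum_nU_n\phi_n\Big\|^2\le\sum_n\sum_{l\in\mathbb Z}|\gamma_l(\phi_n,\phi_n)|\le2\sum_n\|U_n\phi_n\|^2 .$$
Splitting $g$ according to the parity of $x\cdot\alpha$ costs another factor $2$ and proves (3).

*Step 2: induction on dimension.* Let $M_r$ be the best constant in $\|D_\alpha g\|^2\le M_r\|g\|_2^2$, over all roots $\alpha$ and all $g$ supported in an affine subspace of dimension $r$. Then $M_0=2\Delta$.

Let $r\ge1$, and let $v\neq0$ be parallel to the subspace supporting $g$. If $\alpha\cdot v\ne0$, the layers in (3) cut this subspace in dimension $r-1$. So $\|D_\alpha g\|^2\le4M_{r-1}\|g\|_2^2$.

Suppose instead that $\alpha\cdot v=0$. After a signed permutation of coordinates, $\alpha=e_1+e_2$. The roots $e_1\pm e_l$ and $e_2\pm e_l$, $l\ge3$, span $\mathbb R^d$. One of them, say $\alpha'$, has $\alpha'\cdot v\ne0$. Then $\alpha''=\alpha-\alpha'$ is also a root, $\alpha''\cdot v\neq0$, and
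$$D_\alpha g=D_{\alpha'}g+D_{\alpha''}\big(g(\cdot-\alpha')\big).$$
Thus $M_r\le16M_{r-1}$, and $M_d\le2\cdot16^d\Delta$.

*Step 3: the spectral measure.* Let $S$ be the spectral measure of $C$. Step 2 says that
$$\int|\hat g|^2|e^{ik\cdot\alpha}-1|^2\,dS\le M_d\int|\hat g|^2\,dk .$$
This extends to complex $g$ because $S$ is symmetric. Every nonnegative continuous function is a uniform limit of functions $|\hat g|^2$. Averaging over $\alpha$ gives $\mathcal E\,dS\le M_d\,dk$. Take $m=S(\{0\})$. ∎

Put $Q_n=Q\cap\Lambda_n$. Theorem 5, the Riemann–Lebesgue lemma and dominated convergence give a constant $\kappa$ and a sequence $\delta_n\to0$, both depending only on $d$, such that
$$\lim_{|x|\to\infty}C(x)=m,\qquad |C(x)-m|\le\kappa\Delta,\tag{4}$$
$$0\le|Q_n|^{-2}\sum_{x,y\in Q_n}C(x-y)-m\le\delta_n\Delta .\tag{5}$$

## 3. Mirror-positive Gibbs measures exist

We consider models with weight $\prod_{x\sim y}W(\sigma_x,\sigma_y)$, of two kinds.

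**(S)** The spin set $A$ is finite, and $W:A^2\to[0,1]$ is symmetric and not identically zero.

**(H)** $A$ and $V$ are as in Theorem 1, normalized so that $V\ge0$, and $W(a,a')=e^{-V(a-a')}$. Configurations are taken modulo additive constants. On a finite connected graph we pin one spin at $0$; it does not matter which. In this section, "Gibbs measure" then means gradient Gibbs measure.

Fix functions $\varphi_1,\varphi_2,\ldots:A\to\mathbb C$ bounded by $1$. In case (H) we require $\varphi_l(a)=e^{ir_la}$ with $r_l\in\mathbb R$. Put $b_l(a,a')=\operatorname{Re}\big(\varphi_l(a)\overline{\varphi_l(a')}\big)$.

**Proposition 6.** There is a translation-invariant Gibbs measure $\mu$ for which every function $C_l(x)=\mathbb E\,b_l(\sigma_0,\sigma_x)$, $x\in Q$, is mirror-positive. Moreover:

(a) On every edge, $\mathbb E[-\log W(\sigma_x,\sigma_y)]<\infty$. In case (S) with $\max W=1$, it is bounded in terms of $|A|$ and $d$ alone.

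(b) If the spins, or in case (H) the gradients, take finitely many values, then the entropy per site of $\mu$ is at least $\lim_n|\Lambda_n|^{-1}\log Z_{\Lambda_n}$. Here $Z_{\Lambda_n}$ is the partition function with free boundary conditions.

*Proof.* Let $J=(J_l)$ be even real functions on $Q$, extended by zero to $\mathbb Z^d$, with $\|J\|=\sum_l\|J_l\|_1<\infty$. For finite connected $\Lambda$, consider the probability measure with partition function
$$Z_\Lambda(J)=\int\prod_{x\sim y\in\Lambda}W(\sigma_x,\sigma_y)\,\exp\Big(\frac12\sum_l\sum_{x,y\in\Lambda}J_l(x-y)\,b_l(\sigma_x,\sigma_y)\Big)d\sigma .$$
Below, $c_1,c_2,\dots$ depend only on the model, on $d$, and on an upper bound for $\|J\|$.

### Step 1: construction of $\mu$

First, $Z_\Lambda(J)\ge e^{-c_1|\Lambda|}$. For discrete spins, use a chessboard configuration of positive weight. For $A=\mathbb R$, take a set $B$ of finite positive measure on which $V$ is bounded, and put the even spins in $[-\delta,\delta]$. For small $\delta$, continuity of translation in $L^1$ leaves each odd spin a set of measure at least $|B|/2$ on which all its gradients lie in $B$.

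Next, the partition function with $W$ replaced by $\sqrt W$ is at most $e^{c_2|\Lambda|}$. In case (H), see this by retaining only the weights on a spanning tree. Dividing the two bounds and using Jensen's inequality gives
$$\mathbb E\sum_{x\sim y\in\Lambda}-\log W(\sigma_x,\sigma_y)\le c_3|\Lambda|.\tag{6}$$

Define a summable kernel by $Y(0)=0$ and
$$Y(x)=\sum_{q\ge2}|2x|^{-qd},\qquad x\in Q\setminus\{0\},$$
where $|\cdot|$ is the Euclidean norm. For $0<t\le1$, put $J^t_l=t2^{-l}Y$. Average the measure on $\Lambda_n$ with interaction $J^t$ over translations by $\Lambda_n$. Let $\mu^t$ be a subsequential limit as $n\to\infty$, and let $\mu$ be a subsequential limit of $\mu^t$ as $t\to0$. These measures are invariant under translations and signed permutations of coordinates.

The limits can be taken on all bounded measurable local functions. This is clear in case (S). In case (H), the gradients along any spanning tree have density at most $e^{c_4|\Lambda_n|}$ with respect to the product of the probability measures proportional to $e^{-V}$. Choose the tree to contain spanning trees of disjoint translates of a fixed cube $D$. Superadditivity and convexity of relative entropy then bound the relative entropy of the averaged marginal on $D$ by $c_5|D|$. The densities are therefore uniformly integrable, uniformly in $n$ and $t$, and the Dunford–Pettis theorem applies.

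The perturbation changes the conditional law in a finite set $D$ by a factor $e^{O(t|D|)}$. Hence $\mu$ satisfies the DLR equations of the unperturbed model. Assertion (a) follows from (6).

For (b), each configuration in $\Lambda_n$ has probability at most $e^{O(t|\Lambda_n|)}/Z_{\Lambda_n}(0)$. So the entropy in $\Lambda_n$ is at least $\log Z_{\Lambda_n}(0)-O(t|\Lambda_n|)$. Subadditivity and concavity of entropy pass this bound to the limits.

It remains to prove (2) for the functions $C_l^t$ of $\mu^t$, for each $t>0$. By symmetry we may take $\alpha=e_1-e_2$.

### Step 2: cubes and cylinders have the same pressure

Consider the tube $\{x:|x_1+x_2|\le N,\ |x_i|\le N\text{ for }i\ge3\}$. Let $P_N$ be its part with $0\le x\cdot\alpha\le N$. Let $T_N$ be its quotient by the translation $N\alpha$. Thus $T_N$ consists of two mirror copies of $P_N$ glued along both end faces. On $T_N$ we use the periodized kernels $J_l^{\rm per}(x)=\sum_{i\in\mathbb Z}J_l(x+iN\alpha)$.

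We claim that $|\Lambda|^{-1}\log Z_\Lambda(J)$ has the same finite limit $\Pi(J)$ along $\Lambda_N$, $P_N$ and $T_N$.

Suppose $\Lambda$ contains $r$ disjoint translates of $D$, where $D$ is a large cube or prism. Drop all long-range terms not internal to one translate, and bound the remaining external edge weights by $1$. In case (H), retain enough of these edges to form a spanning tree after the translates are contracted, and integrate their gradients. This gives
$$\log Z_\Lambda(J)\le r\log Z_D(J)+r\,o(|D|)+O(|\Lambda|-r|D|).$$
Translates of a large cube or prism pack $\mathbb Z^d$ with density tending to one. So the upper limit along any of the three families is at most the lower limit along cubes or prisms. Only the lower bound for $T_N$ remains.

Let $z(\eta)$ be the partition function of $P_N$ with the spins on its end faces fixed to $\eta$. In case (H), pin a spin in an end face. Long-range terms that leave a half or involve an end face contribute $o(N^d)$. Counting the edges in the end faces twice can only lower the weight. Therefore
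$$Z_{T_N}(J)\ge e^{-o(N^d)}\int z(\eta)^2\,d\eta .$$
There is a set $G$ of measure $e^{o(N^d)}$ with $\int_Gz\ge\frac12Z_{P_N}(J)$. In case (S), take all $\eta$. In case (H), (6) and the growth of $V$ show that all heights are bounded by a fixed power of $N$ with probability at least $\frac12$. This gives a set of measure $e^{O(N^{d-1}\log N)}$. Cauchy–Schwarz now yields $Z_{T_N}(J)\ge e^{-o(N^d)}Z_{P_N}(J)^2$, proving the claim.

### Step 3: a dense family of admissible perturbations

Let $\ell^1_\alpha$ be the space of even, $\theta_\alpha$-invariant, summable real functions on $Q$. Call $K\in\ell^1_\alpha$ *admissible* if
$$K(x)=\int e^{-\omega|x\cdot\alpha|}\cos(k\cdot x)\,\rho(d\omega,dk)\qquad\text{whenever }x\cdot\alpha\ne0,\tag{7}$$
for a positive measure $\rho$ on $(0,\infty)\times\alpha^\perp$ with $\sum_{n\ge1}\int e^{-n\omega}d\rho<\infty$.

*If every $J_l$ is admissible, then the measure on $T_N$ satisfies (1) for every $\theta_{\alpha,j}$, with $F$ supported in the half $j\le x\cdot\alpha\le j+N$.*

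We write this out for $j=0$; other $j$ are identical. In case (H), pin a spin on the mirror. For $u=x\cdot\alpha$ and $v=y\cdot\alpha$ in $(0,N)$, summing (7) gives
$$J_l^{\rm per}(x-\theta_\alpha y)=\mathbf 1_{x-y\in Q}\int\frac{e^{-\omega(u+v)}+e^{-\omega(2N-u-v)}}{1-e^{-2N\omega}}\cos(k\cdot(x-y))\,d\rho .$$
This is a positive semidefinite kernel in $x,y$. So the interaction between the two open halves has the form $\sum_iF_i\cdot(F_i\circ\theta_\alpha)$, with real functions $F_i$ of one half. The rest of the weight has the form $F_0\cdot(F_0\circ\theta_\alpha)$. Expanding the exponential and fixing the spins on the end faces writes the left side of (1) as a sum of integrals of squares.

Next, the Fourier representation of the Poisson kernel gives, for $x\in\mathbb R^d$ with $x\cdot\alpha\ne0$,
$$|x|^{-d}=\mathrm{const}\int_{\alpha^\perp}\int_{|k|}^\infty e^{-\omega|x\cdot\alpha|/\sqrt2}\,e^{ik\cdot x}\,d\omega\,dk ,$$
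with a positive constant. Rescaling and taking convolution powers, $|2x|^{-qd}$ has the form (7) with a positive measure $\rho_q$. This measure satisfies $\int e^{-n\omega}d\rho_q=(\sqrt2\,n)^{-qd}$. Hence $Y$ is admissible, with measure $\sum_{q\ge2}\rho_q$.

For $q\ge2$ and any real vector $y\in\alpha^\perp$, put
$$Y_{q,y}(x)=\tfrac12\big(|2(x-y)|^{-qd}+|2(x+y)|^{-qd}\big)\quad\text{if }x\cdot\alpha\ne0,$$
and $Y_{q,y}(x)=0$ otherwise. This function has the form (7) with the signed measure $\cos(k\cdot y)\rho_q$. Let $\mathcal K$ be the linear span of the $Y_{q,y}$ and of the finitely supported even functions on $Q\cap\alpha^\perp$. Then:

*For $K\in\mathcal K$ and $t'>0$, the kernel $t'Y-sK$ is admissible for all sufficiently small $s>0$.*

Moreover, *$\mathcal K$ is dense in $\ell^1_\alpha$.* If not, some nonzero bounded, even, $\theta_\alpha$-invariant function $w$ annihilates $\mathcal K$. It vanishes on $\alpha^\perp$. Choose $x_0$ in its support with $|x_0\cdot\alpha|$ minimal, and let $y$ be the projection of $x_0$ onto $\alpha^\perp$. On the support of $w$, the distance to $y$ is minimized exactly at $x_0$ and $\theta_\alpha x_0$. Since $w$ is even and annihilates $Y_{q,y}$,
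$$0=\sum_{x:\,w(x)\neq0}w(x)\Big(\frac{|x_0-y|}{|x-y|}\Big)^{qd}\longrightarrow2w(x_0)\qquad(q\to\infty).$$
This is a contradiction.

### Step 4: transfer from cylinders to cubes

Fix $l$, $t>0$ and $K\in\mathcal K$. Let $J'$ be $J^t$ with $J^t_l$ replaced by $J^t_l-sK$, where $s>0$ is small enough that all its kernels are admissible. Let $C'$ be a subsequential pointwise limit of
$$|T_N|^{-1}\sum_{z:\ z,\,z+x\in T_N}\mathbb E_{T_N,J'}\,b_l(\sigma_z,\sigma_{z+x}).$$
Then $|C'|\le1$, and $C'$ is even and $\theta_\alpha$-invariant. It also satisfies (2) for our root $\alpha$. To see this, apply Step 3 in the mirror $j+z\cdot\alpha$ to the real and imaginary parts of $\sum_xa_x\varphi_l(\sigma_{z+x})$, and average over $z$.

Write $\langle K,C\rangle=\sum_{x\in Q}K(x)C(x)$. Apply Jensen's inequality on cubes at $J^t$, and on cylinders at $J'$. By Step 2,
$$\frac s2\langle K,C^t_l\rangle\ \ge\ \Pi(J^t)-\Pi(J')\ \ge\ \frac s2\langle K,C'\rangle .\tag{8}$$

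Now fix $j$ and $a$ as in (2). There is a finitely supported $K_a\in\ell^1_\alpha$ such that the left side of (2) equals $\langle K_a,C\rangle$ for all even, $\theta_\alpha$-invariant $C$. Choose $K\in\mathcal K$ with $\|K-K_a\|_1\le\delta$. By (8),
$$\langle K_a,C_l^t\rangle\ge\langle K_a,C'\rangle-2\delta\ge-2\delta .$$
Let $\delta\to0$, and then $t\to0$. ∎

## 4. Random surfaces

### Proof of Theorem 1

Apply Proposition 6 with $(r_l)$ an enumeration of the rationals, obtaining a gradient Gibbs measure $\mu$. By (4) and continuity, for all $r\in\mathbb R$ and $x\in Q$,
$$\mathbb E\big[1-\cos r(h_x-h_0)\big]\le2\kappa\,\mathbb E\big[1-\cos r(h_\alpha-h_0)\big].$$
If $p<2$, integrate against $|r|^{-1-p}dr$. If $p=2$, divide by $r^2$ and use Fatou's lemma as $r\to0$. In either case
$$\mathbb E|h_x-h_0|^p\le2\kappa\,\mathbb E|h_\alpha-h_0|^p .$$
The right side is finite by Proposition 6(a). Every odd site has an even neighbour, so $\sup_{x\in\mathbb Z^d}\mathbb E|h_x-h_0|^p<\infty$.

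We now lift $\mu$ to heights. Independently of $\nabla h$, take $X_n$ uniform in $\Lambda_n$. Take an independent $U$, uniform in $[0,1]$ if $A=\mathbb R$ and equal to $0$ if $A=\mathbb Z$. Set
$$H^n_x=h_x-h_{X_n}+U .$$
The law of $(H_0^n,\nabla h)$ has density at most $1$ with respect to the product of the reference measure on $A$ and $\mu$. Also $\mathbb E|H^n_0|^p$ is bounded. Hence a subsequence of the laws of $H^n$ converges, on all bounded measurable functions, to a probability measure $\nu$. It has finite $p$-th moment and gradient law $\mu$.

A fixed translation changes the law of $H^n$ by $o(1)$ in total variation, so $\nu$ is translation invariant. Given $U$ and $X_n\notin D$, the field $H^n$ satisfies the DLR equation in the finite set $D$. Since $\mathbb P(X_n\in D)\to0$, the measure $\nu$ is Gibbs. ∎

### Proof of Theorem 2

For an integer $M\ge1$, let $\mathbb P_{\Lambda,M}$ be $\mathbb P_\Lambda$ conditioned on $|h|\le M$. Put $g=|h|$.

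We use the absolute-value FKG property of [3], whose proof we recall. The possible functions $g$ form a distributive lattice. The weight of $g$ is $2^{\operatorname{comp}(g)}$, where $\operatorname{comp}(g)$ counts the components of $\{g>0\}$. Odd sites always have $g>0$, and each even site with $g>0$ joins its odd neighbours together. The number of components of a graph is supermodular in its edge set. So the law of $g$ satisfies the FKG lattice condition.

If $\Lambda\subset\Lambda'$, conditioning $\mathbb P_{\Lambda',M}$ on the decreasing event $\{g=0\text{ on }\partial\Lambda\}$ gives $\mathbb P_{\Lambda,M}$ in $\Lambda$. Thus the law of $g$ increases with the domain, to a limit $\mathbb P$ that does not depend on the exhaustion. This limit is invariant under $Q$ and under all the reflections $\theta_{\alpha,j}$.

For a given mirror, exhaust by $\ell^1$-balls of odd radius centred at an even site of that mirror. Then (1) shows that $C(x)=\operatorname{Cov}(g_0,g_x)$ is mirror-positive on $Q$. Also $\Delta=\frac12\mathbb E(g_\alpha-g_0)^2\le2$.

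Next we show that $m=0$. Fix an even domain $\Lambda\ni0$ and an even site $x\notin\Lambda\cup\partial\Lambda$. In any larger domain, $\{g_x\le j\}$ is a sublattice containing the minimal configuration. Applying FKG on this sublattice and passing to the limit gives
$$\mathbb E[g_0\mathbf 1_{g_x\le j}]\ge\mathbb P(g_x\le j)\,\mathbb E_{\Lambda,M}\,g_0 .$$
Summing over $0\le j<M$ yields $C(x)\le M(\mathbb Eg_0-\mathbb E_{\Lambda,M}\,g_0)$. Letting $x\to\infty$ and then $\Lambda\uparrow\mathbb Z^d$ gives $m=0$. By (4),
$$\operatorname{Var}g_0\le2\kappa\qquad\text{for every }M.\tag{9}$$

For even $k\ge2$ and $h_0=k$, replace $h$ by $k-h$ on the component of $\{h\ne k/2\}$ containing $0$. This map is injective, preserves the boundary values and the bound $|h|\le M$, and makes $h_0=0$. Hence $\mathbb P(g_0=k)\le2\mathbb P(g_0=0)$.

By (9) and Chebyshev's inequality, some value of $g_0$ has probability at least $c_d>0$. So $\mathbb P(g_0=0)\ge c_d/2$, and (9) gives $(\mathbb Eg_0)^2\le4\kappa/c_d$. Thus $\mathbb Eg_0^2$ is bounded independently of $M$.

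For a given $\Lambda$, take $M$ so large that the conditioning is void. Monotonicity in the domain then bounds $\mathbb E_\Lambda h_x^2$ for even $x$. Odd sites differ by one from their neighbours. ∎

## 5. The Potts antiferromagnet

For a $Q$-invariant law $\mu$ of colourings, define
$$S_n=|Q_n|^{-1}\sum_{x\in Q_n}\big(\zeta^{\sigma_x}-\zeta^{\sigma_{x+e_1}}\big),\qquad \mathcal M(\mu)=\lim_n\|S_n\|_{L^2(\mu)} .$$
By the ergodic theorem, $\mathcal M(\mu)^2$ is the average of $|\mathbb E\zeta^{\sigma_0}-\mathbb E\zeta^{\sigma_{e_1}}|^2$ over the $Q$-ergodic components of $\mu$.

A proper colouring is the reduction modulo $3$ of a homomorphism $h$. It determines $\nabla h$, and is determined by $\nabla h$ and $\sigma_0$. Colourings and gradients therefore have the same entropy.

We use two known results.

**Lanford–Ruelle theorem** [22, Ch. 4]. A $Q$-invariant measure of maximal entropy on proper colourings is Gibbs: its conditional laws in finite sets are uniform.

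**Sheffield's theorems** [24, Ch. 8, summarized in §1.2.4]. Consider a periodic convex nearest-neighbour gradient potential. A *minimal phase* is an ergodic gradient Gibbs measure that minimizes the specific free energy at its slope. The minimum value is the surface tension. A phase is *smooth* if it is the gradient of a Gibbs measure on heights, and *rough* otherwise. Then:

1. The surface tension is convex, and strictly convex in the interior of its domain.
2. If an interior slope has a rough minimal phase, that is its only minimal phase.

These apply to homomorphisms, with period lattice $Q$, through the change of variables $h\mapsto(h-\mathbf 1_{\mathbb Z^d\setminus Q})/2$, with $h$ taken even on $Q$. The specific free energy is minus the entropy.

**Lemma 7.** Every $Q$-ergodic measure $\mu$ of maximal entropy on proper 3-colourings has $\mathcal M(\mu)>0$.

*Proof.* A *Kempe cluster* is a component of the set of sites carrying one of two specified colours. We use the cluster swaps familiar from [25]. Exchange the two colours on all such clusters that meet a finite set $D$ and lie in a given box. This is an involution that fixes the outside of the box, so it preserves every Gibbs measure. Letting the box grow gives:

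$(*)$ *Swapping the finite Kempe clusters of a given pair of colours that meet $D$ preserves every Gibbs measure.*

*Step 1: the gradient of $\mu$ is smooth.* Strict convexity and the symmetry $h\mapsto-h$ show that this gradient law is a minimal phase of slope zero.

Apply the proof of Theorem 1 with $V(\pm1)=0$ and $V=\infty$ elsewhere. By Proposition 6(b), it gives a translation-invariant Gibbs measure on heights whose gradient has maximal entropy. Almost every $Q$-ergodic component of it gives a smooth minimal phase of slope zero. By Sheffield's second statement, no minimal phase of slope zero is rough. So the gradient law of $\mu$ is the gradient of a Gibbs measure $\nu$ on heights.

*Step 2: there is an infinite Kempe cluster.* The existence of one, for some pair of colours, is a tail event determined by $\nabla h$. By extremal decomposition it suffices to show that it has probability one when $\nu$ is tail trivial.

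Suppose instead that all Kempe clusters of $\sigma=h\bmod3$ are almost surely finite. By $(*)$, the law of $\sigma$ is invariant under all transpositions of colours, hence under $\sigma\mapsto\sigma+1$.

Choose $u\in(0,1)$ that is not a value of the distribution function of $h_0$. Let $q$ be the $u$-quantile of $h_0$, and $q_n$ its conditional $u$-quantile given $h$ outside $\Lambda_n$. Tail triviality and backward martingale convergence give $q_n\to q$ almost surely. But $h_0-q_n$ is a function of $\nabla h$. So $h_0$, and hence $\sigma_0$, is almost surely a function of $\nabla h$. This contradicts invariance under $\sigma\mapsto\sigma+1$, which leaves $\nabla h$ unchanged.

*Step 3: the infinite cluster is unique.* By ergodicity, and after permuting colours, we may assume that $O=\{x:\sigma_x\ne0\}$ has an infinite cluster $\mu$-almost surely. Each cluster of $O$ has two possible colourings by $\{1,2\}$. Let $\tilde\mu$ be obtained by choosing these independently and uniformly, given $O$.

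Given $O\cap\Lambda_n$, the entropy of the colouring of $\Lambda_n$ under $\mu$ is at most $\log2$ times the number of clusters of $O\cap\Lambda_n$. Under $\tilde\mu$ it attains this value up to $O(n^{d-1})$. So $\tilde\mu$ also has maximal entropy, and is Gibbs.

Fix a site $x$. Under $\tilde\mu$, given $O$, the probability that no neighbour of $x$ has colour $1$ is at least $2^{-2d}$. On that event, given all other colours, $\sigma_x=1$ with probability at least $1/3$. Hence, for every event $E$ determined by $O\setminus\{x\}$,
$$\tilde\mu(E,\ x\in O)\ge\tfrac13\,2^{-2d}\,\tilde\mu(E).$$
The law of $O$ is the same under $\mu$ and $\tilde\mu$, so it is $Q$-ergodic and insertion tolerant. These are the only properties needed in the Burton–Keane argument [8], run by opening a box that meets several infinite clusters. Thus the infinite cluster of $O$ is unique.

*Step 4: magnetization.* Under $\mu$, the colouring of the infinite cluster is constant by ergodicity. Say it has colour $1$ on even sites and colour $2$ on odd sites. By $(*)$, finite clusters contribute nothing to $\mu(\sigma_x=1)-\mu(\sigma_x=2)$. This difference is therefore positive for even $x$ and negative for odd $x$. So $\operatorname{Im}\mathbb E\zeta^{\sigma_0}>0>\operatorname{Im}\mathbb E\zeta^{\sigma_{e_1}}$. ∎

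### Proof of Theorem 3

For finite $\beta$, let $\mu_\beta$ be given by Proposition 6, with $\varphi_l(a)=\zeta^a$ and $W(a,a')=e^{-\beta\mathbf 1_{a=a'}}$.

By the mean ergodic theorem, the middle expression in (5) is the squared $L^2$ distance between $|Q_n|^{-1}\sum_{x\in Q_n}\zeta^{\sigma_x}$ and its limit. The same holds on the odd sublattice, by translation invariance. Since $\Delta\le2$,
$$\|S_n\|_{L^2(\mu_\beta)}\le\mathcal M(\mu_\beta)+2\sqrt{2\delta_n}\qquad\text{for all $n$ and $\beta$.}\tag{10}$$

Suppose $\mathcal M(\mu_\beta)\to0$ along a sequence $\beta\to\infty$, and let $\mu$ be a weak subsequential limit. By Proposition 6(a), an edge is monochromatic with probability $O(1/\beta)$, so $\mu$ is supported on proper colourings. The partition function at any $\beta$ is at least the number of proper colourings. Proposition 6(b) and upper semicontinuity of entropy therefore show that $\mu$ has maximal entropy.

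Almost every $Q$-ergodic component of $\mu$ then has maximal entropy, so $\mathcal M(\mu)>0$ by Lemma 7. But (10) gives $\|S_n\|_{L^2(\mu)}\le2\sqrt{2\delta_n}$ for all $n$, so $\mathcal M(\mu)=0$. This is a contradiction.

Hence $\mathcal M(\mu_\beta)\ge c>0$ for all large $\beta$. The $Q$-ergodic components of $\mu_\beta$ are Gibbs measures, and one of them satisfies the required bound. The case $\beta=\infty$ is Lemma 7.

Finally, a cyclic shift of the colours multiplies $\mathbb E\zeta^{\sigma_0}-\mathbb E\zeta^{\sigma_{e_1}}$ by $\zeta$, and translation by $e_1$ multiplies it by $-1$. This gives six distinct measures. ∎

## 6. Ising interfaces: proof of Theorem 4

After a signed permutation of coordinates, we are in one of two cases.

- If $\mathbf n_1=\mathbf n_2=\mathbf n_3=0$, put $R'=\{\pm e_i\pm e_j:i<j\le3\}$ and $v=e_4$.
- If $\mathbf n_1=\dots=\mathbf n_4$, put $R'=\{e_i-e_j:i\ne j,\ i,j\le4\}$ and $v=e_1+\dots+e_4$.

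In both cases $R'$ is orthogonal to $\mathbf n$ and $v$. It is also isometric to the three-dimensional root system of §2, since $A_3\cong D_3$. So Theorem 5 applies on the lattice $Q'$ generated by $R'$.

For a measure $\nu$, let $\nu^y$ be the law of $(\sigma_{y+x})_x$. For $\varepsilon>0$, let $\nu_\varepsilon$ be the plus state in the external field $\varepsilon\,x\cdot\mathbf n$. It is the monotone limit of plus-boundary measures along any exhaustion, and it is tail trivial. By FKG, $\nu_\varepsilon^y$ depends only on $y\cdot\mathbf n$ and increases stochastically with it.

Put $F_x=L^{-1}\sum_{l=1}^L\sigma_{x+lv}$. Using an exhaustion symmetric in a given mirror, (1) shows that $\operatorname{Cov}(F_0,F_x)$ is mirror-positive on $Q'$ under each $\nu_\varepsilon^y$. Tail triviality gives $m=0$. By (4), for $\alpha\in R'$,
$$\operatorname{Var}F_0\le\tfrac\kappa2\,\mathbb E(F_\alpha-F_0)^2\qquad\text{for every }L.\tag{11}$$
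This inequality passes to all weak limits of the measures $\nu_\varepsilon^y$.

Choose a lattice vector $e$ with $e\cdot\mathbf n>0$. The field is unbounded, so $\nu_\varepsilon(\sigma_{je})\to\pm1$ as $j\to\pm\infty$. Choose $j_\varepsilon$ with
$$\nu_\varepsilon(\sigma_{j_\varepsilon e})\ge0\ge\nu_\varepsilon(\sigma_{(j_\varepsilon-1)e}).$$
Along a sequence $\varepsilon\to0$, the measures $\nu_\varepsilon^{j_\varepsilon e}$ converge to some $\nu$, and $\varepsilon j_\varepsilon\,e\cdot\mathbf n$ converges to some $b\in[-\infty,\infty]$. Then
$$\nu(\sigma_0)\ge0\ge\nu(\sigma_{-e}).\tag{12}$$
If $b$ is infinite, all spins equal its sign. Otherwise $\nu$ is a Gibbs state in the uniform field $b$. For $b\ne0$ that state is unique, by the Lee–Yang theorem, and has constant nonzero magnetization [11, Ch. 3]. Thus (12) forces $b=0$.

By monotonicity, $\nu^y$ has limits $\nu^{\pm\infty}$ as $y\cdot\mathbf n\to\pm\infty$. These are translation-invariant zero-field Gibbs states satisfying (11). Bodineau's theorem [4] says that, for $\beta>\beta_c$, every such translation-invariant Gibbs state has the form $\lambda\mu^++(1-\lambda)\mu^-$.

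Under $\mu^\pm$ we have $F_x\to\pm m^*$ in $L^2$ as $L\to\infty$, where $m^*>0$ is the spontaneous magnetization. So the right side of (11) tends to $0$, while the left side tends to $4\lambda(1-\lambda)(m^*)^2$. Hence $\lambda\in\{0,1\}$. By (12) and monotonicity, $\nu^{\pm\infty}=\mu^\pm$.

For the last assertion, let $y\in\mathbb Z^d$ satisfy $y\cdot\mathbf n>0$. Under $\nu$, the mean of $L^{-1}\sum_{l=1}^L\sigma_{ly}$ tends to $m^*$. Since $\nu$ is stochastically dominated by $\mu^+$, this average converges to $m^*$ in probability. Likewise it converges to $-m^*$ if $y\cdot\mathbf n<0$.

For non-parallel $\mathbf n,\mathbf n'$, choose $y$ with $y\cdot\mathbf n>0>y\cdot\mathbf n'$. The two corresponding states are then mutually singular. When $d\ge5$ there are uncountably many pairwise non-parallel vectors with three zero coordinates. Uncountably many mutually singular measures cannot all be mixtures of one countable family, so there are uncountably many extremal Gibbs states. ∎
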